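\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage{mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remarkintro}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\ideala}{\mathfrak{a}}
\newcommand{\idealq}{\mathfrak{q}}
\newcommand{\maxid}{\mathfrak{m}}
\newcommand{\primid}{\mathfrak{p}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\fppf}{{\text{\rm fppf}}}
\newcommand{\syn}{{\text{\rm syn}}}
\newcommand{\perf}{{\text{\rm perf}}}
\newcommand{\dirlim}{\varinjlim}
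\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Flat coverings of arithmetic surfaces]
      {Flat coverings of arithmetic surfaces and points in the syntomic topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every two-dimensional complete local domain whose residue field is algebraic over a
finite field has a finite extension that is a complete intersection, in mixed as well as in equal
characteristic. We deduce that the fppf coverings of a regular scheme of finite type over the
integers all have syntomic refinements if and only if the dimension is at most two. In this range,
the absolute integral closures of the strictly local rings are stalks at points of both the small
fppf topos and the small syntomic topos. The proof combines three explicit equations, a Belyi
theorem for the open $p$-adic disc, and tilting.
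\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Flat coverings came into algebraic geometry with Grothendieck's theory of descent, and they cannot be
avoided once non-smooth group schemes appear. Their local structure is as complicated as it could be,
since every finite algebra over a field occurs as a fiber. The \emph{syntomic coverings}, which
Fontaine and Messing \cite{FM} used in $p$-adic Hodge theory, are far more accessible. They are locally
given by as many equations as the codimension dictates, so they can be written down, deformed and lifted.
It is thus important to know when an fppf covering can be replaced by a syntomic one.

The same difficulty appears with topos-theoretical points. Gabber and Kelly \cite{GK} described the
local rings for most of the usual Grothendieck topologies, but not for the fppf topology.
Schr\"oer \cite{Sch} produced points of the small fppf topos by a transfinite recursion that runs
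through all finite flat algebras. Their stalks are \emph{fppf-local rings}, that is, local rings over
which every fppf covering has a section. De Jong \cite{dJ} had already asked for a description of such
rings, with a view towards direct images along closed embeddings, where the issue is to lift flat coverings.

There is one concrete supply of fppf-local rings. If $A$ is a henselian local domain, then its
\emph{absolute integral closure} $A^+$, the integral closure in an algebraic closure of the field of
fractions, is fppf-local (\cite{Sch}, Proposition 4.2). To be a stalk for a small topos, however,
$A^+$ has to be a direct limit of objects from the site. Suppose $A$ is excellent, regular and
two-dimensional. For the fppf site there is then no problem, because normal finite extensions of $A$ are flat.
For the syntomic site we meet a question about singularities:
\emph{Is every surface singularity the image of a complete intersection under a finite morphism?}

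Our main result is that the answer is yes for all singularities of arithmetic surfaces, and of surfaces
over finite fields:

\begin{maintheorem}[see Thm.\ \ref{singularities}]
Let $B$ be a two-dimensional complete local noetherian domain whose residue field is algebraic over a
finite field. Then there is a finite extension $B\subset C$ where $C$ is a local complete intersection ring.
\end{maintheorem}

Equivalently, rings like $\ZZ_p[[x]]^+$ and $\FF_p[[x,y]]^+$ are filtered direct limits of finite
complete intersections. Nothing is assumed about the prime $p$, the ramification or the type of the
singularity. Together with an obstruction in dimension three, this settles the comparison of flat and
syntomic coverings for regular arithmetic schemes:

\begin{maintheorem}[see Thm.\ \ref{dichotomy}]
Let $X$ be a regular scheme of finite type over $\ZZ$. Every fppf covering of $X$ admits a syntomic
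refinement if and only if $\dim(X)\leq 2$.
\end{maintheorem}

In particular, for $\dim(X)\leq 2$ each fppf covering of $X$ lifts, after refinement, along every closed
embedding $X\subset X'$, and torsors over $X$ under arbitrary fppf sheaves of groups are trivialized by syntomic
coverings. We also obtain points whose construction involves no ordinal numbers:

\begin{maintheorem}[see Thm.\ \ref{points}]
Let $X$ be a regular scheme of finite type over $\ZZ$, and $A$ be the strictly local ring at a closed point.
Then $\Spec(A^+)$ is an inverse limit of affine syntomic $X$-schemes if and only if $\dim(A)\leq 2$.
In this case, $A^+$ is the stalk of the structure sheaf at a point of the small syntomic topos, and at a
point of the small fppf topos.
\end{maintheorem}

Let us compare this with earlier work on finite coverings of singularities. Coverings by regular schemes
were found for rational double points by Artin \cite{Artin} in characteristic $p$, and by
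Carvajal-Rojas, Ma, Polstra, Schwede and Tucker \cite{CMPST} in mixed characteristic with $p>5$. They cannot
exist in general, because they force the local fundamental group to be finite. For a complete regular local ring $A$
with residue characteristic $p>0$, the algebra $A^+$ is flat, at least after $p$-adic completion, by the theorems of
Hochster and Huneke \cite{HH} and Bhatt \cite{Bhatt2}. This gives no control over finite extensions. In fact,
Bhatt \cite{Bhatt1} showed that cones over abelian surfaces have no finite Cohen--Macaulay extension, so
our first theorem does not extend to dimension three. Such cones also underlie the obstruction used here.

The proof starts in characteristic $p$. A generic projection maps the singularity onto a hypersurface
with a curve of nodes. These nodes can be separated on a double covering, which is defined by three equations.
The equations have poles along a single curve, and the damage done by clearing the poles is repaired
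by the Frobenius map. The idea of combining a projection with Frobenius goes back to Cowsik and Nori \cite{CN}.
In mixed characteristic there is no Frobenius map. Here we use polynomials like those of Belyi \cite{Belyi}
to move all ramification into the special fiber, and pass to characteristic $p$ by the tilting equivalence of
Scholze \cite{Scholze} and Kedlaya and Liu \cite{KL}. Witt vectors transport complete intersections back
modulo $p^n$, and an approximation in the manner of Elkik \cite{Elkik} removes the error.
Direct limits of syntomic algebras also occur in the perfectoid work of \v{C}esnavi\v{c}ius and Scholze \cite{CS},
where they arise by adjoining roots of monic polynomials.

The text proceeds as follows. Section \ref{recollection} collects facts on syntomic algebras.
Section \ref{positive} has the construction in characteristic $p$. Section \ref{disc} deals with coverings
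of the $p$-adic disc, and prepares for the case of mixed characteristic in Section \ref{mixed}.
The consequences for flat coverings are drawn in Section \ref{applications}, and Section \ref{three}
shows that they fail in higher dimensions. We close with the points, in Section \ref{section points}.

\begin{remarkintro}
The hypothesis on the residue field is needed only to ensure that certain local class groups are torsion.
We make no claim for surfaces with other residue fields, in particular not for complex surfaces.
The rings $C$ are not asserted to be reduced. Note also that the second theorem is about coverings of
$X$ itself, and not about coverings of arbitrary $X$-schemes.
\end{remarkintro}

\section{Recollection: Syntomic algebras}
\label{recollection}

A morphism is \emph{syntomic} if it is flat, locally of finite presentation, and its fibers are locally
complete intersections. We use the following local description (\cite{Stacks}, Tags 00ST, 00SW, 00SY).
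If the fiber of
\begin{equation}
\label{presentation}
D=A[z_1,\ldots,z_n]/(g_1,\ldots,g_r)
\end{equation}
over $A$ has dimension $n-r$ at some point, then $D$ is syntomic over $A$ near this point. Conversely, each
syntomic algebra is locally of this form.

\begin{definition}
A \emph{finite complete intersection} over a local ring $A$ is a nonzero finite $A$-algebra that has a
presentation (\ref{presentation}) with $n=r$.
\end{definition}

Such an algebra is syntomic, and hence free as a module.

\begin{lemma}
\label{basic}
Let $A$ be a henselian local noetherian ring.
\begin{enumerate}
\item[(i)] If $V\ra\Spec(A)$ is syntomic with nonempty closed fiber, then $V$ has a point with values in a
local finite complete intersection over $A$.
\item[(ii)] If $\bar{C}$ is a finite complete intersection over $A/\ideala$, there is a local finite complete
intersection $C$ over $A$ and an $A$-algebra homomorphism $\bar{C}\ra C/\ideala C$.
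\item[(iii)] Suppose $A$ is regular. A finite local $A$-algebra is a finite complete intersection over $A$
if and only if it is a complete intersection ring of dimension $\dim(A)$.
\end{enumerate}
\end{lemma}

\proof
Suppose $n=r$ in (\ref{presentation}), and consider an isolated point of the closed fiber. As $A$ is henselian,
the local ring at this point is a direct factor of $D$ and finite over $A$ (\cite{EGA}, Theorem 18.5.11).
It has the form $D[z_0]/(ez_0-1)$ with $e$ idempotent, so it is a finite complete intersection.
For (i), choose a chart (\ref{presentation}) around a closed point of the closed fiber, and add $n-r$ equations
lifting a system of parameters of the fiber at this point. For (ii), lift the equations of $\bar{C}$.
In both cases the preceding observation applies.

As to (iii), a complete intersection ring of dimension $\dim(A)$ is Cohen--Macaulay, hence flat over $A$. Its closed
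fiber is a quotient by a regular sequence, hence a complete intersection. So the algebra is syntomic, and being
local it has the desired presentation. The converse is clear.
\qed

\begin{lemma}
\label{closure}
For a regular henselian local ring $A$, the following are equivalent:
\begin{enumerate}
\item[(i)] Every finite extension domain $A\subset B$ has a finite extension that is a local complete intersection ring.
\item[(ii)] Every finite extension domain $A\subset B$ has an $A$-algebra homomorphism to a finite complete intersection over $A$.
\item[(iii)] The algebra $A^+$ is a filtered direct limit of finite complete intersections over $A$.
\end{enumerate}
\end{lemma}

\proof
A homomorphism as in (ii) is injective, because its kernel meets $A$ trivially and $B$ is a domain integral over $A$.
So (i) and (ii) are equivalent by Lemma \ref{basic}. Clearly (iii) implies (ii). For the converse, it suffices to
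factor each homomorphism from a finitely presented $A$-algebra to $A^+$ over a finite complete intersection
(\cite{Stacks}, Tag 07C3). Its image $B\subset A^+$ is finite over $A$. Choose $B\ra C$ as in (ii), and a prime ideal
$\idealq\subset C$ with $\idealq\cap A=0$. Then $B\subset C/\idealq$ is an integral extension of domains, so the inclusion
$B\subset A^+$ extends to $C/\idealq$.
\qed

\section{Construction of complete intersections in characteristic $p$}
\label{positive}

Let $k$ be an algebraically closed field of characteristic $p>0$, and $A=k[[x,y]]$, with maximal ideal $\maxid$ and
field of fractions $K$. The letter $q$ denotes powers of $p$. Let $A\subset B$ be a finite extension, where $B$ is a
normal domain with field of fractions $L$. Then $B$ is Cohen--Macaulay, so it has an $A$-basis $b_1,\ldots,b_d$.
For the next two lemmas we assume that $K\subset L$ is separable and $d\geq 3$.

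We form the generic projection. Let $T=(T_1,\ldots,T_d)$ be indeterminates, and set
$$
A'=A[T]_{\maxid A[T]},\qquad B'=B\otimes_AA',\qquad R=A'[1/x],\qquad \theta=\sum T_ib_i.
$$
Then $A'$ is a two-dimensional regular local ring, $B'$ is a normal domain, and $R$ is a principal ideal domain.
A prime $\idealq\subset A'$ of height one is either generated by a prime element of $A$, or satisfies $\idealq\cap A=0$.
We call it \emph{vertical} or \emph{horizontal}, respectively. In the second case $A'_\idealq$ is a localization of $K[T]$.

Let $\tilde{L}$ be a Galois closure of $L$, with embeddings $\sigma_1,\ldots,\sigma_d:L\ra\tilde{L}$. The conjugates
$\theta_j=\sum_i T_i\sigma_j(b_i)$ are linearly independent linear forms, so the differences $\theta_i-\theta_j$ with $i<j$ are
pairwise non-associated prime elements of $\tilde{L}[T]$. Write
$$
F(z)=\prod_j(z-\theta_j)\in A'[z]
$$
for the minimal polynomial of $\theta$. The determinant of $1,\theta,\ldots,\theta^{d-1}$ with respect to $b_1,\ldots,b_d$ lies in $A[T]$,
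and has the form
\begin{equation}
\label{index form}
\pm\det(\sigma_j(b_i))^{-1}\prod_{i<j}(\theta_i-\theta_j)=a\rho,
\end{equation}
where $a\in A$ and the polynomial $\rho\in A[T]$ is primitive. Thus $\rho$ lies in no vertical prime, and it is a uniformizer
at each horizontal prime containing it.

\begin{lemma}
\label{nodes}
There are $c,\alpha\in R$, a monic polynomial $H\in R[z]$ of degree $d-2$, and a polynomial $G\in R[z]$ of degree less than $d$ with
\begin{equation}
\label{normal form}
F=(z-c)(z-c+\alpha\rho)H+\rho^2G.
\end{equation}
\end{lemma}

\proof
We have to solve (\ref{normal form}) modulo $\rho^2$. By the Chinese Remainder Theorem, it suffices to do so over the
completion $O$ of $A'_\idealq$, for each prime $\idealq$ of height one containing $\rho$. Choose a prime of $\tilde{L}[T]$ above $\idealq$.
After renumbering, it is generated by $\theta_1-\theta_2$, and it contains no other difference $\theta_i-\theta_j$ with $i<j$.
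The completion $\tilde{O}$ at this prime is an \'etale Galois extension of $O$, whose Galois group therefore preserves the set
$\{\theta_1,\theta_2\}$. So $\theta_1+\theta_2$ and the coefficients of $H=\prod_{j\geq 3}(z-\theta_j)$ lie in $O$.
The common residue class of $\theta_1$ and $\theta_2$ is invariant too, and hence represented by some $c\in O$.
With $\alpha=(2c-\theta_1-\theta_2)/\rho\in O$ we get
$$
(z-\theta_1)(z-\theta_2)=(z-c)(z-c+\alpha\rho)+(c-\theta_1)(c-\theta_2),
$$
and the last summand is divisible by $\rho^2$.
\qed

\medskip
Fix such a decomposition, and put $\gamma=(\theta-c)H(\theta)/\rho$.

\begin{lemma}
\label{generators}
Let $\idealq\subset A'$ be a prime of height one.
\begin{enumerate}
\item[(i)] If $\idealq$ is horizontal, then $B'_\idealq=A'_\idealq[\theta,\gamma]$.
\item[(ii)] If $\idealq$ is vertical and $b\in B'_\idealq$, then $b^q\in A'_\idealq[\theta]$ for some $q$.
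\end{enumerate}
\end{lemma}

\proof
Write $S=A'_\idealq[\theta]$. Suppose $\idealq$ is horizontal. Equation (\ref{normal form}) gives
$$
\gamma^2+\alpha H(\theta)\gamma+H(\theta)G(\theta)=0,
$$
so $\gamma\in B'_\idealq$ by normality. By (\ref{index form}), the $A'_\idealq$-module $B'_\idealq/S$ vanishes if $\rho\notin\idealq$, and has
length one otherwise. In the latter case $\gamma\notin S$, because $(z-c)H$ is monic of degree $d-1$. This proves (i).

Now suppose $\idealq=\primid A'$ is vertical, and let $\Omega$ be an algebraic closure of $\kappa(\idealq)=\kappa(\primid)(T)$.
For an $A'$-algebra homomorphism $\tau:B'\ra\Omega$, the values $\tau(b_i)$ are algebraic over $\kappa(\primid)$, so they are determined by
$\tau(\theta)=\sum T_i\tau(b_i)$. Hence the finite extension $S\subset B'_\idealq$ is bijective on maximal ideals, with purely inseparable
residue field extensions. So $b^q-s$ lies in the Jacobson radical of $B'_\idealq$, for some $q$ and some $s\in S$.
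A power of this radical is contained in $S$, because $B'_\idealq/S$ has finite length. Applying a further Frobenius power gives (ii).
\qed

\medskip
We now drop the assumptions on $L$ and $d$.

\begin{proposition}
\label{three equations}
Suppose that for each $b\in B$ there is some $q$ with $b^q\in A+xB$. Then $B$ has a finite extension that is a local
complete intersection ring of embedding dimension at most five.
\end{proposition}

\proof
It suffices to find an $A$-algebra homomorphism $A[B^q]\ra C$, for some $q$, where $C$ is a local finite complete
intersection over $A$ with at most three generators. Indeed, its composition with $b\mapsto b^q$ is a finite homomorphism $B\ra C$,
which is injective on $A$ and hence injective.

Let $B_s\subset B$ be the subring of elements separable over $K$. It is normal, inherits our hypothesis, and contains
a Frobenius power of $B$. So we may assume that $L$ is separable. If $d\leq 2$, then $B=A[z]/(f)$ for a monic polynomial $f$, and we take $C=B$.
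Now let $d\geq 3$, and consider the following polynomials in $R[z,u,w]$:
\begin{equation}
\label{equations}
f_1=u^2-H(z),\qquad f_2=(z-c)u-\rho w,\qquad f_3=w^2+\alpha uw+G(z).
\end{equation}
Give $z,u,w$ the weights $2,d-2,d$. The parts of highest weight are
\begin{equation}
\label{leading}
u^2-z^{d-2},\qquad zu-\rho w,\qquad w^2,
\end{equation}
of weights $n_1=2d-4$, $n_2=d$ and $n_3=2d$. For $N$ sufficiently large, each
$$
e_i=x^{Nn_i}f_i\bigl(z_1/x^{2N},\,u_1/x^{(d-2)N},\,w_1/x^{dN}\bigr)
$$
is the corresponding form (\ref{leading}) in the new indeterminates $z_1,u_1,w_1$, plus terms of lower weight with coefficients in $xA'$. Set
$$
C'=A'[z_1,u_1,w_1]/(e_1,e_2,e_3).
$$
Modulo the forms (\ref{leading}) we have $z^d=z^2u^2=\rho^2w^2=0$, so all three indeterminates are nilpotent.
Therefore each monomial of large weight is, in $C'$, a linear combination of monomials of smaller weight.
So $C'$ is finite over $A'$, and its closed fiber is supported by the origin. It follows that $C'$ is a local finite
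complete intersection, and in particular a free $A'$-module.

In the ring $C'[1/x]=R[z,u,w]/(f_1,f_2,f_3)$ we compute
$$
F(z)=(z-c)^2u^2+\alpha\rho(z-c)u^2+\rho^2G(z)=\rho^2\bigl(w^2+\alpha uw+G(z)\bigr)=0.
$$
Hence there is an $A'$-algebra homomorphism $\varphi:\Frac(B')\ra C'\otimes_{A'}\Frac(A')$ with $\varphi(\theta)=z$. It satisfies
$$
\varphi(\gamma)=(z-c)u^2/\rho=uw.
$$
In particular, both $\varphi(\theta)$ and $\varphi(\gamma)$ lie in $C'[1/x]$.

We claim that each $b\in B$ has a power $b^q$ with $\varphi(b^q)\in C'$. The free module $C'$ is the intersection of the $C'_\idealq$, where
$\idealq\subset A'$ runs through the primes of height one, and $\varphi(b)$ lies in almost all of them. So we may treat one $\idealq$ at a time.
If $x\notin\idealq$, we apply Lemma \ref{generators}. If $\idealq=xA'$, choose $m$ with $x^m\varphi(B)\subset C'_\idealq$, which is
possible since $B$ is a finite $A$-module. Raising the relation from our hypothesis to a Frobenius power gives $b^q\in A+x^mB$ for large $q$,
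whence $\varphi(b^q)\in C'_\idealq$. This proves the claim.

Applying it to $b_1,\ldots,b_d$, we obtain an $A$-algebra homomorphism $A[B^q]\ra C'$. Its domain is finitely presented. So the homomorphism,
and the equations $e_i$ with the shape described above, are already defined over $A[T]_f$ for some $f\notin\maxid A[T]$.
Since $k$ is infinite, we can substitute for $T$ a vector in $k^d$ at which $f$ is a unit of $A$. This yields the desired algebra $C$.
\qed

\medskip
To verify the hypothesis of the proposition, we use a theorem of G\"ohner (\cite{Goehner}, Theorem 4.5):
\emph{The divisor class group of a two-dimensional complete normal local domain with residue field $\bar{\FF}_p$ is a torsion group.}

\begin{theorem}
\label{equal}
Every two-dimensional complete local noetherian domain $B$ of characteristic $p$ with residue field $k=\bar{\FF}_p$ has a finite
extension that is a local complete intersection ring of embedding dimension at most five.
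\end{theorem}

\proof
We may assume that $B$ is normal. Choose a prime $\primid\subset B$ of height one. By G\"ohner's theorem, it is the radical of a
principal ideal $xB$. The normalization of $B/\primid$ has the form $k[[s]]$, and $s^q\in B/\primid$ for large $q$. Let $y\in B$ be a lift of $s^q$.
Then $x,y$ is a system of parameters, and $B$ is finite over $A=k[[x,y]]$. As $k[[s]]^q=k[[s^q]]$, we have $B^q\subset A+\primid$.
A further Frobenius power lies in $A+xB$, and Proposition \ref{three equations} applies.
\qed

\section{Coverings of the $p$-adic disc}
\label{disc}

Let $k$ be an algebraically closed field of characteristic $p>0$, and $W=W(k)$ its ring of Witt vectors.
Tilting applies to coverings that are \'etale after inverting $p$. The following variant of Belyi's Theorem puts us in this situation.

\begin{proposition}
\label{belyi}
Let $B$ be a two-dimensional complete local noetherian domain of characteristic zero with residue field $k$. After replacing $B$ by
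a finite extension domain, there is a discrete valuation ring $V$ finite over $W$ and a finite extension $V[[x]]\subset B$
that becomes \'etale after inverting $p$.
\end{proposition}

\proof
By Cohen's Structure Theorem, there is a finite extension $W[[t]]\subset B$, which is generically \'etale.
By Weierstra\ss\ Preparation, it is \'etale after inverting $p$ and some distinguished polynomial. Enlarge $W$ to a ring $V$ containing
the roots of this polynomial, and replace $B$ by the normalization of an irreducible component of $B\otimes_WV$.
Now $V[[t]]\subset B$ is \'etale after inverting $p\prod_{i=1}^n(t-a_i)$, for distinct elements $a_1,\ldots,a_n\in\maxid_V$.

Suppose $n\geq 2$. Choose a power $q>1$ of $p$ divisible by $a_1-a_2$ in $V$, and consider
$$
t'=\phi(t)=(t-a_1)(t-a_2)^{q-1}.
$$
This polynomial is distinguished, so $V[[t]]=V[[t']][t]/(\phi(t)-t')$ is finite free over $V[[t']]$. The derivative is
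$$
\frac{d\phi}{dt}=(t-a_2)^{q-2}(a_1-a_2)\Bigl(1+\frac{q}{a_1-a_2}(t-a_1)\Bigr),
$$
and the last factor is a unit in $V[[t]]$. In other words, the new critical point lies outside the open disc.
So $V[[t']]\subset V[[t]]$ is \'etale after inverting $pt'$, and $V[[t']]\subset B$ is \'etale after inverting
$pt'\prod_{i\geq 3}(t'-\phi(a_i))$. Thus we have lowered $n$.

By induction and a translation, we arrive at an extension $V[[t]]\subset B$ that is \'etale after inverting $pt$.
The prime $(t)$ has residue characteristic zero, so the ramification over it is tame. Let $e$ be a common multiple of the
ramification indices, put $x=t^{1/e}$, and replace $B$ by its integral closure in $\Frac(B)(x)$. By Abhyankar's Lemma, the new
ring is \'etale over $V[[x]]$ above the prime $(x)$. Over $V[[x]][1/px]$ it is \'etale by base change.
\qed

\medskip
For such extensions, an approximate solution produces an exact one. This is a special case of the results of Elkik \cite{Elkik}.
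We give the argument, because we need a bound that does not depend on the target.

\begin{lemma}
\label{newton}
Let $A$ be a noetherian ring, and $B$ a finite $A$-algebra that becomes \'etale after inverting $p$. Then there is an integer $n\geq 1$ with the
following property: If $C$ is a $p$-adically complete $A$-algebra without $p$-torsion, and there is an $A$-algebra homomorphism
$B\ra C/p^nC$, then there is also an $A$-algebra homomorphism $B\ra C$.
\end{lemma}

\proof
Write $B=A[z_1,\ldots,z_r]/J$. The map $\delta:J/J^2\ra B^r$ given by partial derivatives becomes bijective after inverting $p$.
So there is a linear map $\sigma:B^r\ra J/J^2$ with $\sigma\delta=p^h$ for some $h\geq 0$. Let $s_i\in J$ represent the images of the
standard basis vectors. Then
$$
p^hf\equiv\sum_i\frac{\partial f}{\partial z_i}s_i\mod J^2\qquad\text{for all $f\in J$.}
$$
Take any $n>2h$, and suppose $\zeta\in C^r$ satisfies $f(\zeta)\in p^nC$ for all $f\in J$. Put $\epsilon_i=s_i(\zeta)/p^h\in p^{n-h}C$.
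The congruence gives $f(\zeta)\equiv\sum_i\frac{\partial f}{\partial z_i}(\zeta)\epsilon_i$ modulo $p^{2n-h}$. By Taylor expansion,
$$
f(\zeta-\epsilon)\in p^{2n-2h}C\subset p^{n+1}C.
$$
Iterating, we get a sequence that converges to a common zero of $J$.
\qed

\section{Construction of complete intersections in mixed characteristic}
\label{mixed}

We keep $k$ and $W$ from the preceding section. Let $V$ be a discrete valuation ring finite over $W$, with uniformizer $\pi$,
and let $\xi\in W[t]$ be the Eisenstein polynomial of $\pi$, of degree $e$. Set
$$
S=W[[t,x]],\qquad A=S/\xi S=V[[x]],\qquad A_0=S/pS=k[[t,x]].
$$
We shall transport complete intersections from $A_0$ to $A$.

Recall that a flat $\ZZ/p^n\ZZ$-algebra whose reduction modulo $p$ is a perfect ring $M$ is canonically isomorphic to $W_n(M)$.
In particular,
$$
W_n((A_0)_\perf)=\bigcup_{m\geq 0}(S/p^nS)[t^{1/p^m},x^{1/p^m}].
$$
Thus for each perfect $A_0$-algebra $M$, the rings $W_n(M)$ and $W(M)$ are $S$-algebras in a functorial way, where $t,x$ act by their
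Teichm\"uller representatives. So $W_n(M)/(\xi)$ and $W(M)/(\xi)$ are $A$-algebras.

\begin{lemma}
\label{witt}
Let $C$ be a finite complete intersection over $A_0$. Each homomorphism from a finitely presented $A$-algebra to
$W_n(C_\perf)/(\xi)$ factors over a finite complete intersection over $A/p^nA$.
\end{lemma}

\proof
Write $C=A_0[z_1,\ldots,z_r]/(g_1,\ldots,g_r)$, and let $M$ be the perfection of the polynomial ring. Then $W_n(M)$ is the union of the rings
$$
Q_m=(S/p^nS)[t^{1/p^m},x^{1/p^m},z_1^{1/p^m},\ldots,z_r^{1/p^m}].
$$
We have $C_\perf=M/\ideala$, where $\ideala$ is generated by all the roots $g_i^{1/p^j}$. Let $J_j\subset W_n(M)$ be the ideal generated by the
$r$ Teichm\"uller representatives $[g_i^{1/p^j}]$, and let $J$ be the union of this ascending chain.

The kernel of the surjection $W_n(M)\ra W_n(C_\perf)$ is generated by the $[a]$ with $a\in\ideala$. For such an element we also have
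$a^{1/p^n}\in\ideala$, so $[a^{1/p^n}]\in J+(p)$. Raising to the power $p^n$ shows $[a]\in J$. So the kernel equals $J$, and
$$
W_n(C_\perf)/(\xi)=\dirlim_j\,\dirlim_m\, Q_m\big/\bigl(\xi,[g_1^{1/p^j}],\ldots,[g_r^{1/p^j}]\bigr).
$$
Here $m$ is taken so large that $Q_m$ contains the indicated elements. The given homomorphism factors over one of the rings $D$ on the right.

Over $A/p^nA$, the ring $D$ has a presentation with $r+2$ indeterminates and $r+2$ equations, two of which define the roots of $t$ and $x$.
Moreover, $D/pD$ is a quotient of $A_0[z_1,\ldots,z_r]^{1/p^m}/(g_1,\ldots,g_r)$, which is finite over $C$.
As $p$ is nilpotent, $D$ is finite over $A/p^nA$. It is nonzero, because it maps to the nonzero ring $C_\perf/(t^e)$.
\qed

\medskip
Next we state the facts needed about tilting. The completion of the field obtained from $V[1/p]$ by adjoining a compatible system of roots
$\pi^{1/p^m}$ is perfectoid, and its tilt is the completed perfection of $k((t))$. Let $M$ be a perfect $A_0$-algebra that is $t$-adically complete,
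has no $t$-torsion, and is integrally closed in $M[1/t]$. Then $(M[1/t],M)$ is a perfectoid affinoid algebra over the tilt, and its
untilt is given by $M^\sharp=W(M)/(\xi)$. The tilting equivalence says the following:

\medskip
\begin{enumerate}
\item[(T 1)] The ring $M^\sharp$ has no $p$-torsion and is integrally closed in $M^\sharp[1/p]$
(\cite{Scholze}, Theorem 5.2 and Lemma 6.2; \cite{KL}, Theorem 3.6.5).
\smallskip
\item[(T 2)] The categories of finite \'etale algebras over $M[1/t]$ and over $M^\sharp[1/p]$ are equivalent
(\cite{Scholze}, Theorems 5.25 and 7.9; \cite{KL}, Theorem 3.6.21).
\end{enumerate}

\begin{lemma}
\label{untilt}
Let $A\subset B$ be a finite extension that becomes \'etale after inverting $p$. For each $n\geq 1$, there is an $A$-algebra homomorphism
$B\ra W_n(A_0^+)/(\xi)$.
\end{lemma}

\proof
Let $M$ be the $t$-adic completion of the perfect ring $A_0^+$. It is perfect and has no $t$-torsion, and $M/t^mM=A_0^+/t^mA_0^+$ for all $m$.
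It is also integrally closed in $M[1/t]=M+A_0^+[1/t]$. To see this, suppose $f\in A_0^+[1/t]$ is a root of a monic polynomial over $M$.
Approximating the coefficients, we find a monic polynomial over $A_0^+$ whose value at $f$ lies in $M\cap A_0^+[1/t]=A_0^+$. Hence $f\in A_0^+$.

Every finite \'etale algebra over $A_0^+[1/t]$ is a product of copies of the base, because this ring is a normal domain with algebraically
closed field of fractions. The ring $A_0^+$ is henselian along $t$, being integral over $A_0$. So $A_0^+[1/t]$ and $M[1/t]$ have
equivalent categories of finite \'etale algebras (\cite{GR}, Proposition 5.4.53). By (T 2), the algebra $B\otimes_AM^\sharp[1/p]$ is a product of
copies of $M^\sharp[1/p]$. A projection gives $B\ra M^\sharp[1/p]$, and its image lies in $M^\sharp$ by (T 1).

It remains to note that the canonical map $W_n(A_0^+)/(\xi)\ra W_n(M)/(\xi)=M^\sharp/p^nM^\sharp$ is bijective. Indeed, $\xi\equiv t^e$ modulo $p$,
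and $t$ is a nonzerodivisor on $A_0^+$ and $M$. So the two sides are filtered by the powers of $p$, with successive quotients
$A_0^+/(t^e)$ and $M/(t^e)$, and these agree.
\qed

\begin{theorem}
\label{unequal}
Every two-dimensional complete local noetherian domain $B$ of characteristic zero with residue field $k=\bar{\FF}_p$ has a finite
extension that is a local complete intersection ring.
\end{theorem}

\proof
By Proposition \ref{belyi}, we may assume that $B$ is finite over $A=V[[x]]$, and \'etale after inverting $p$.
Choose $n$ as in Lemma \ref{newton}. By Theorem \ref{equal} and Lemma \ref{closure}, we can write $A_0^+=\dirlim C_\lambda$ as a filtered
direct limit of finite complete intersections over $A_0$. Since $A_0^+$ is perfect, and $W_n$ commutes with filtered direct limits, we have
$$
W_n(A_0^+)/(\xi)=\dirlim W_n((C_\lambda)_\perf)/(\xi).
$$
The homomorphism from Lemma \ref{untilt} factors over one of the terms on the right. By Lemma \ref{witt}, it then factors over a finite
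complete intersection over $A/p^nA$. Now Lemma \ref{basic} gives a local finite complete intersection $C$ over $A$ and a homomorphism
$B\ra C/p^nC$. The ring $C$ is finite free over $A$, hence $p$-adically complete and without $p$-torsion. By the choice of $n$, there is an
$A$-algebra homomorphism $B\ra C$. It is finite, and injective as in Lemma \ref{closure}.
\qed

\section{Applications to flat coverings}
\label{applications}

We first remove the assumptions that the rings are complete and that their residue fields are algebraically closed.

\begin{proposition}
\label{local refinement}
Let $A$ be an excellent regular local ring. Suppose either that $\dim(A)\leq 1$, or that $\dim(A)=2$ and the residue field is algebraic over a finite field.
Let $U\ra\Spec(A)$ be either finite and surjective, or flat and locally of finite presentation with nonempty closed fiber.
Then there is a syntomic $A$-scheme $V$ with nonempty closed fiber, and an $A$-morphism $V\ra U$.
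\end{proposition}

\proof
Let $\tilde{A}$ be the completion of the strict henselization of $A$. The scheme $U$ has a point with values in a finite extension domain
$\tilde{A}\subset B$. This is clear in the finite case. In the flat case there is a point with values in a nonzero finite flat $\tilde{A}$-algebra
(\cite{EGA}, Corollary 17.16.2 and Theorem 18.5.11), and we divide by a minimal prime.

The ring $B$ has a finite extension $C$ that is a local complete intersection ring. In dimension at most one we take the normalization, and in dimension
two we use Theorems \ref{equal} and \ref{unequal}. By Lemma \ref{basic}, we have $C=\tilde{A}[z_1,\ldots,z_r]/(g_1,\ldots,g_r)$.

Since $A$ is excellent, the homomorphism $A\ra\tilde{A}$ is regular. By Popescu's Theorem, $\tilde{A}$ is a filtered direct limit of smooth
$A$-algebras $A_i$ (\cite{Stacks}, Tag 07GC). For large $i$, the equations are defined over $A_i$, and our point of $U$ is defined over
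$C_i=A_i[z_1,\ldots,z_r]/(g_1,\ldots,g_r)$. Let $v\in\Spec(C_i)$ be the image of the closed point of $\Spec(C)$. It lies over the closed point of $\Spec(A)$,
and is isolated in its fiber over $A_i$. So an open neighborhood $V$ of $v$ is syntomic over $A_i$, and hence over $A$.
\qed

\begin{theorem}
\label{singularities}
Let $B$ be a two-dimensional complete local noetherian domain whose residue field is algebraic over a finite field. Then there is a finite
extension $B\subset C$ where $C$ is a local complete intersection ring.
\end{theorem}

\proof
Choose a complete regular local subring $A\subset B$ over which $B$ is finite. Apply Proposition \ref{local refinement} to $U=\Spec(B)$, and then
Lemma \ref{basic}. This gives an $A$-algebra homomorphism from $B$ to a local finite complete intersection, which is injective as in Lemma \ref{closure}.
\qed

\medskip
The same argument, together with Lemma \ref{closure}, shows:

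\begin{corollary}
\label{ind-syntomic}
If the ring $A$ in Proposition \ref{local refinement} is henselian, then $A^+$ is a filtered direct limit of finite complete intersections over $A$.
\end{corollary}

\begin{theorem}
\label{refinement}
Let $X$ be an excellent regular scheme of dimension at most two. Suppose that the residue fields at the points of codimension two are algebraic over
finite fields. Then every fppf covering of $X$, and every finite surjective morphism to $X$, is refined by a syntomic covering.
\end{theorem}

\proof
Given $a\in X$, choose a member $U\ra X$ whose image contains $a$, and apply Proposition \ref{local refinement} over $\O_{X,a}$.
We may assume that $V$ is of the form (\ref{presentation}). Then $V$ and the morphism $V\ra U$ spread out over a neighborhood of $a$.
After shrinking, we get a syntomic morphism $V_a\ra X$ that factors over $U$ and has $a$ in its image. These morphisms form the desired covering.
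\qed

\begin{corollary}
\label{lifting}
Let $X$ be as in Theorem \ref{refinement}.
\begin{enumerate}
\item[(i)] For each closed embedding $X\subset X'$, every fppf covering of $X$ is refined by the restriction of a syntomic covering of $X'$.
\item[(ii)] Every torsor over $X$ under an fppf sheaf of groups is trivial on a syntomic covering.
\end{enumerate}
\end{corollary}

\proof
The second assertion is immediate. For the first, we may assume that the members of the covering are syntomic charts (\ref{presentation}), taken over
the traces on $X$ of affine open subsets of $X'$. Lift their equations. The resulting $X'$-schemes are syntomic near all points lying over $X$.
Their syntomic loci, together with $X'\smallsetminus X$, cover $X'$.
\qed

\section{Flat coverings in dimension three}
\label{three}

The obstruction in higher dimensions comes from Grothendieck's Purity Theorem (\cite{SGA2}, Expos\'e X, Theorem 3.4):
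\emph{For a local complete intersection ring of dimension at least three, the spectrum and the punctured spectrum have the same finite \'etale coverings.}
We apply it to a Cohen--Macaulay quotient of the cone over an abelian surface.

Let $\ell$ be $2$ or $3$, and $\Lambda=\ZZ[1/\ell,\zeta]$, where $\zeta$ is a primitive $\ell$-th root of unity. Consider the following elliptic curve
$E$ over $\Lambda$, with an automorphism of order $\ell$:
\begin{align*}
v^2&=u^3-u, & (u,v)&\longmapsto(u,-v) && \text{if $\ell=2$},\\
v^2+v&=u^3, & (u,v)&\longmapsto(\zeta u,v) && \text{if $\ell=3$}.
\end{align*}
The function $u$, respectively $v$, defines an invariant finite morphism $E\ra\PP^1$. The cyclic group $\Gamma$ of order $\ell$ acts diagonally on
the abelian surface $J=E\times E$, and the finite surjective morphism
$$
h:J\lra\PP^1\times\PP^1\lra\operatorname{Sym}^2(\PP^1)=\PP^2
$$
is invariant. Put $\shL=h^*\O(1)$. The graded ring $\Sigma=\bigoplus_{n\geq 0}H^0(J,\shL^{\otimes n})$ is finite over the homogeneous coordinate ring
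$\Lambda[s_0,s_1,s_2]$. Let the generator of $\Gamma$ act in degree $n$ by $\zeta^n$ times the natural action.
The complement of $s_0=s_1=s_2=0$ in $\Spec(\Sigma)$ is
$$
Z=J\times_{\PP^2}(\AA^3\smallsetminus 0),
$$
and $\Gamma$ acts freely on $Z$, because it does so on the second factor. The ring of invariants $B_0=\Sigma^\Gamma$ is a finite extension of
$\Lambda[t_0,t_1,t_2]$, where $t_i=s_i^\ell$.

\begin{lemma}
\label{flat cone}
The ring $B_0$ is flat over $\Lambda[t_0,t_1,t_2]$.
\end{lemma}

\proof
On each fiber of $J$, the sheaf $\shL$ is ample, so $H^1(J,\shL^{\otimes n})=0$ for $n\neq 0$. Thus the graded pieces of $\Sigma$ are locally free over $\Lambda$,
and commute with base change. The same holds for $B_0$, as $\ell$ is invertible. By the fiberwise criterion for flatness, we may replace $\Lambda$ by a residue field.
Then $H^0(Z/\Gamma,\O)=B_0$, and
$$
H^1(Z/\Gamma,\O)=\Bigl(\bigoplus_{n\in\ZZ}H^1(J,\shL^{\otimes n})\Bigr)^\Gamma=H^1(J,\O_J)^\Gamma=0.
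$$
The last group vanishes because the automorphism multiplies the invariant differential of $E$ by $\zeta$. So the graded module $B_0$ has depth three,
and is therefore free.
\qed

\begin{proposition}
\label{obstruction}
Let $A$ be a regular local ring of dimension at least three. Choose $\ell\in\{2,3\}$ invertible in $A$, and elements $t_0,t_1,t_2$ that are part of a
regular system of parameters. Then
$$
B=B_0\otimes_{\ZZ[1/\ell][t_0,t_1,t_2]}A
$$
is finite and faithfully flat over $A$, and no syntomic $A$-scheme with nonempty closed fiber has an $A$-morphism to $\Spec(B)$.
\end{proposition}

\proof
The first assertion follows from Lemma \ref{flat cone}. Suppose a syntomic scheme as in the second assertion exists. Its image is open, hence all of $\Spec(A)$.
Passing to the completed strict henselization at the prime $(t_0,t_1,t_2)$, we may assume that $A$ is complete and three-dimensional, with separably closed
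residue field $k$. By Lemma \ref{basic}, there is an $A$-algebra homomorphism from $B$ to a local finite complete intersection $C$.

The ring $C$ is strictly local. By the Purity Theorem, every finite \'etale covering of its punctured spectrum $Y$ has a section.
So the morphism $Y\ra Z/\Gamma$ lifts to $Z$, and yields a morphism $g:Y\ra J$. Its composition with $h$ and the $\ell$-th power map of $\PP^2$ is
$(t_0:t_1:t_2)$. Multiplication by $\ell^j$ on $J$ is a finite \'etale covering too, so for each $j\geq 0$ there is some $g_j:Y\ra J$ with $g=\ell^jg_j$.

Let $L$ be the residue field at a generic point of $Y$, which is finite over $\Frac(A)$. Extend the $\maxid_A$-adic valuation to $L$.
The residue field $\Omega$ of this extension is finite over $k(t_1/t_0,t_2/t_0)$, and the image of $\Lambda$ in $\Omega$ lies in $k$. Since $J$ is proper, $g$ and $g_j$ specialize to points
$\bar{g},\bar{g}_j\in J_k(\Omega)$ with $\bar{g}=\ell^j\bar{g}_j$. The point $\bar{g}$ lies over the generic point $(t_0:t_1:t_2)$ of $\PP^2_k$, so it makes $\Omega$
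into a finite extension of the function field of $J_k$. Multiplication by $\ell^j$ has degree $\ell^{4j}$. Hence the degree of this extension is divisible by
$\ell^{4j}$ for all $j$, contradiction.
\qed

\begin{theorem}
\label{dichotomy}
Let $X$ be a regular scheme of finite type over $\ZZ$. Every fppf covering of $X$ admits a syntomic refinement if and only if $\dim(X)\leq 2$.
\end{theorem}

\proof
If $\dim(X)\leq 2$, the points of codimension two are closed and have finite residue fields, so Theorem \ref{refinement} applies.
Otherwise, choose a closed point $a\in X$ whose local ring has dimension at least three. The algebra from Proposition \ref{obstruction} spreads out to
a finite flat covering $U$ of a neighborhood of $a$. The fppf covering formed by $U$ and $X\smallsetminus\{a\}$ has no syntomic refinement.
\qed

\section{Points in the syntomic topos}
\label{section points}

Let $X$ be a scheme. Following \cite{Sch}, we write $X_\fppf$ for the topos of sheaves on the site of flat $X$-schemes locally of finite presentation,
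with the fppf coverings. Likewise $X_\syn$ denotes the topos of sheaves on the site of syntomic $X$-schemes, with the syntomic coverings.
All schemes are taken from a fixed universe.

\begin{theorem}
\label{points}
Let $X$ be a regular scheme of finite type over $\ZZ$, and $A$ be the strictly local ring at a closed point $a\in X$. The following are equivalent:
\begin{enumerate}
\item[(i)] We have $\dim(A)\leq 2$.
\item[(ii)] The $X$-scheme $\Spec(A^+)$ is the inverse limit of a pro-object $(U_i)_{i\in I}$ of affine syntomic $X$-schemes.
\end{enumerate}
In this case, $F\mapsto\dirlim\Gamma(U_i,F)$ is the stalk functor for a point of $X_\syn$, and also for a point of $X_\fppf$.
For both points, the stalk of the structure sheaf is $A^+$.
\end{theorem}

\proof
Suppose (i) holds, and let $\Spec(R)\subset X$ be an affine open neighborhood of $a$. The ring $A$ is excellent, so $A^+$ is a filtered direct limit
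of finite complete intersections over $A$, by Corollary \ref{ind-syntomic}. Since $A$ is a filtered direct limit of \'etale $R$-algebras, each of them is a
filtered direct limit of syntomic $R$-algebras. The criterion used in Lemma \ref{closure} shows that the same is true for $A^+$. This gives (ii).

Now suppose (ii). The local domain $A^+$ is absolutely integrally closed, and hence fppf-local (\cite{Sch}, Proposition 4.2).
Let $(V_\alpha\ra V)_\alpha$ be a covering in either of the two sites, and $U_i\ra V$ an $X$-morphism. Then $\Spec(A^+)\ra V$ lifts to some $V_\alpha$.
As $V_\alpha\ra V$ is locally of finite presentation, the composition $U_j\ra U_i\ra V$ already lifts for a suitable index $j$.
This is the condition for a pro-object to define a point (\cite{SGA4}, Expos\'e IV, 6.8.7), and the stalk of the structure sheaf is
$\dirlim\Gamma(U_i,\O)=A^+$.

Finally, assume that (ii) holds and $\dim(A)\geq 3$. Apply the preceding paragraph to the covering of $X$ from the proof of Theorem \ref{dichotomy}.
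The image of each $U_j$ contains $a$, so some $U_j$ has an $X$-morphism to $U$. This contradicts Proposition \ref{obstruction}.
\qed

\end{document}
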